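\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{question}[subsection]{Question}

\newcommand{\wh}{\widehat}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Littlewood's problem on zeros]
 {The number of zeros of a sum of cosines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a set of $N$ non-negative integers. Littlewood asked how few
zeros $\sum_{a \in A}\cos at$ can have in a period.

The best previous lower bound known to us is $(\log\log N)^{1-o(1)}$, due
to Bedert. We improve this exponentially, showing that the sum changes
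sign $\gg \sqrt{\log N}$ times.

The proof, like an iteration of Sanders, collects the $L^1$-mass of
a Fourier transform one scale at a time. It does not determine the true
order of the minimum, for which the known upper bound is a power of $N$.
\end{abstract}

\maketitle

\section{Notation and introduction}\label{intro}

Our Fourier analysis takes place on $\Z$ and on the circle $\T:=\R/\Z$.
For $x \in \T$ we put $e(x):=e^{2\pi i x}$ and let $|x|$ be the distance
from $x$ to $0$. A finitely supported $w:\Z \rightarrow \mathbb{C}$ has
transform
\begin{equation*}
\wh{w}(x):=\sum_{k \in \Z}{w(k)e(kx)},
\end{equation*}
which is real and even when $w$ is real and even. For a continuous
function $\psi$ on $\T$, the norm $\|\psi\|_{A(\T)}$ is the sum of the
moduli of its Fourier coefficients. A \emph{sign change} of a non-zero
real trigonometric polynomial is a zero of odd order.

Our main result is the following.
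\begin{theorem}\label{cosines}
Suppose that $A$ is a set of $N$ non-negative integers, with $N$
sufficiently large. Then the function
\begin{equation*}
x \mapsto \sum_{a \in A}{\cos 2\pi a x}
\end{equation*}
has at least $c\sqrt{\log N}$ sign changes on $\T$, where $c>0$ is an
absolute constant.
\end{theorem}

In \S\ref{context} we review earlier work, state a more general theorem
and identify the ideas that we borrow. In \S\ref{few} we give two
examples, and show that a polynomial with few sign changes has little
$L^1$-mass on most scales near the origin. The iteration of
\S\ref{fourier} goes the other way: it finds mass on almost every scale,
provided that the coefficients are modelled by a step function with no
small positive values. We construct such a model in \S\ref{physical}. The
two estimates are compared in \S\ref{result}, where we also discuss what
stops the argument from going further.

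\section{Littlewood's problem in context}\label{context}

Let $\mathcal{Z}(N)$ be the least number of zeros on $\T$ of
$\sum_{a\in A}\cos 2\pi ax$, as $A$ ranges over sets of $N$ non-negative
integers. Problem 22 in Littlewood's book \cite{Lit} amounts to the
following.
\begin{question}\label{q}
How does $\mathcal{Z}(N)$ grow with $N$?
\end{question}
Littlewood suggested that the answer might be close to $N$. This was
disproved by Borwein, Erd\'elyi, Ferguson and Lockhart \cite{BEFL}. Their
upper bound was improved to $\mathcal{Z}(N) \ll (N\log N)^{2/3}$ by
Ju\v{s}kevi\v{c}ius and Sahasrabudhe \cite{JS} and by Konyagin
\cite{K20}.

Lower bounds have come slowly. Following work of Borwein and Erd\'elyi
\cite{BE}, it was shown independently by Erd\'elyi \cite{E16} and
Sahasrabudhe \cite{Sah} that $\mathcal{Z}(N) \rightarrow \infty$.
Sahasrabudhe obtained the rate $(\log\log\log N)^{1/2-o(1)}$, and
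Erd\'elyi \cite{E20} raised the exponent to $1-o(1)$. The strongest
result of which we are aware is in \cite{Bed}.
\begin{theorem}\emph{(Bedert)}
We have $\mathcal{Z}(N) \geq (\log\log N)^{1-o(1)}$.
\end{theorem}
Our argument applies to any bounded non-negative integer coefficients.
\begin{theorem}\label{main}
Suppose that $M$ is a positive integer, that
$w:\Z \rightarrow \{0,1,\dots,M\}$ is even and finitely supported, and
that $N:=\sum_k w(k)$ is sufficiently large in terms of $M$. Then the
number of sign changes of $\wh{w}$ is $\gg_M \sqrt{\log N}$.
\end{theorem}
Theorem \ref{cosines} follows on taking $w=\chi_A+\chi_{-A}$ and $M=2$.
There is also a consequence for algebraic polynomials.
\begin{corollary}
Suppose that $P(z)=\sum_{k=0}^n{c_kz^k}$ has
$c_k=c_{n-k} \in \{0,\dots,M\}$ for all $k$, and that $P(1)$ is
sufficiently large in terms of $M$. Then $P$ has
$\gg_M \sqrt{\log P(1)}$ distinct zeros on the unit circle.
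\end{corollary}
\begin{proof}
Apply Theorem \ref{main} to the coefficients of $z^{-n}P(z^2)$.
\end{proof}

The idea of collecting Fourier mass in stages appears in a paper of Sanders \cite{San} on a different
problem, that of bounding $\|\wh{\chi_A}\|_1$ from below when $A$ is a
subset of $\mathbb{F}_2^n$ of density close to $1/3$. He passes along a
chain of subspaces. At each stage the density prevents the averages $t$ of
$\chi_A$ over cosets from all being $0$ or $1$. He measures this failure
by $t(1-t)$ and converts it into Fourier mass on characters which have
not yet been used.

We work instead with intervals of dyadic lengths, and keep
a local average inside a range of values which our model function never
takes. The reason for doing so is that this method tells us \emph{where}
the mass lies. The use of an intermediate value argument to find such
averages is as in Green and Konyagin \cite{GK}. Sanders controls the cost
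of his iteration by Chang's theorem, whereas we count discontinuities.

We also use the solution of Littlewood's $L^1$ conjecture, due to Konyagin
\cite{K81} and to McGehee, Pigno and Smith \cite{MPS}. The form below
follows from the generalized Hardy inequality of \cite{MPS}, and it is the
only substantial result that we quote.
\begin{theorem}\label{mps}
Suppose that $h:\Z \rightarrow \Z$ is finitely supported and not
identically zero. Then $\|\wh{h}\|_{L^1(\T)} \gg \log |\supp h|$.
\end{theorem}
The strategy of bounding $L^1$-norms by numbers of sign changes, and of
using Theorem \ref{mps} to show that the coefficients are piecewise
periodic, belongs to \cite{BE,E16,Sah,Bed}. Our gain in that part of the
argument comes from a multiplier which is only small at the sign changes,
and which therefore has low degree and small coefficients. We find it by
the pigeonhole argument familiar from Siegel's lemma.

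\section{Polynomials with few sign changes}\label{few}

Two examples explain the hypotheses of Theorem \ref{main}. If
$w(k)=\max\{n-|k|,0\}$ then $\wh{w}$ is a multiple of a Fej\'er kernel and
never changes sign, so some bound on the coefficients is needed. Next,
\begin{equation}\label{signed}
\sum_{k=0}^{n-1}{(-1)^k\cos 2\pi(2k+1)x}
=\frac{1-(-1)^n\cos 4\pi n x}{2\cos 2\pi x}
\end{equation}
has $n$ terms and changes sign only at $\pm 1/4$. Thus we shall also have
to use the fact that $w \geq 0$.

For the rest of the paper $w$, $M$ and $N$ are as in Theorem \ref{main}.
Implied constants may depend on $M$, and $N$ is large in terms of $M$. We
put
\begin{equation*}
f:=\wh{w}, \qquad \Lambda:=\log N, \qquad
Z:=\{0\}\cup\{\textrm{sign changes of } f\}, \qquad d:=|Z|.
\end{equation*}

Suppose that $\psi \geq 0$ has $\|\psi\|_{A(\T)}<\infty$, and that $f$ is
everywhere non-negative, or everywhere non-positive, on $\{\psi>0\}$. Then
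Parseval's formula gives
\begin{equation}\label{onesign}
\int_\T{|f|\psi} = \left|\int_\T{f\psi}\right| \leq M\|\psi\|_{A(\T)}.
\end{equation}
We build our functions $\psi$ from the tents
$T_\sigma(x):=\max\{1-|x|/\sigma,0\}$, where $0<\sigma \leq 1/2$. These
have non-negative Fourier coefficients, so
$\|T_\sigma\|_{A(\T)}=T_\sigma(0)=1$.

\begin{lemma}\label{whitney}
For $0<\delta\leq 1/2$ we have
\begin{equation*}
\int_{\dist(x,Z) \geq \delta}{|f(x)|dx} \ll d\log(2/\delta).
\end{equation*}
Moreover $\|f\|_1 \ll d\Lambda$.
\end{lemma}
\begin{proof}
For $0<\sigma \leq 1/2$ the set
$\{x:\sigma \leq \dist(x,Z) \leq 2\sigma\}$ is a union of at most $2d$
arcs, each of length at most $\sigma$. Let $y$ be the midpoint of one of
them. The function $T_\sigma(\cdot-y)$ is at least $1/2$ on that arc, and
is positive only on an arc which misses $Z$. By (\ref{onesign}) the
integral of $|f|$ over the arc is at most $2M$. Summing over the arcs and
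over $\sigma=\delta,2\delta,4\delta,\dots$ proves the first claim.

For the second, take $\delta=1/N$. The points within $1/N$ of $Z$ have
measure at most $2d/N$, and $|f| \leq N$.
\end{proof}

Near the origin we can do much better, because $f$ is even and so a single
test function can cover many scales. Define
\begin{equation*}
\mathcal{G}:=\{x \in \T: 0<|x|<1/4 \textrm{ and }
|z| \notin [|x|/2,2|x|] \textrm{ for all } z \in Z\}.
\end{equation*}
\begin{lemma}\label{good}
We have $\int_{\mathcal{G}}{|f|} \leq 6Md$.
\end{lemma}
\begin{proof}
The set $\mathcal{G}\cap(0,1/4)$ is obtained from $(0,1/4)$ by deleting at
most $d-1$ closed intervals, so it is a union of at most $d$ open
intervals. Let $[\alpha,\beta]$ be a compact subinterval of one of these.
Then $f$ has no sign change in $[\alpha/2,2\beta]$. Since $f$ is even, it
has one sign on the whole set $\{x:\alpha/2 \leq |x| \leq 2\beta\}$.

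The trapezium $V_\beta:=2T_{2\beta}-T_\beta$ equals $1$ for
$|x| \leq \beta$ and vanishes for $|x| \geq 2\beta$. Hence
$\psi:=V_\beta-V_{\alpha/2}$ is non-negative, is supported on
$\{\alpha/2 \leq |x| \leq 2\beta\}$, equals $1$ on
$\{\alpha \leq |x| \leq \beta\}$, and has $\|\psi\|_{A(\T)} \leq 6$. By
(\ref{onesign}),
\begin{equation*}
\int_{\alpha \leq |x| \leq \beta}{|f(x)|dx} \leq 6M.
\end{equation*}
Let $[\alpha,\beta]$ exhaust the open interval, and sum over the
intervals.
\end{proof}

\section{An iteration over scales}\label{fourier}

\subsection{The trivial comparison}

Theorem \ref{mps} and Lemma \ref{whitney} together give
\begin{equation*}
\Lambda \ll \|f\|_1 \ll d\Lambda,
\end{equation*}
which says nothing about $d$. The polynomial (\ref{signed}) shows why:
all but a bounded amount of its $L^1$-mass lies close to its two sign
changes. To use Lemma \ref{good} we must find mass on $\mathcal{G}$
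itself.

\subsection{An iteration lemma}

Suppose that $0<\theta \leq 1$ and $K,\Delta \geq 1$. A
\emph{$(\theta,K,\Delta)$-model} for $w$ is a compactly supported step
function $u:\R \rightarrow \{0\}\cup[\theta,M]$ with at most $K$
discontinuities, such that
\begin{equation}\label{disc}
\left|\sum_{k \in \Z\cap[a,b)}{w(k)}-\int_a^b{u}\right| \leq \Delta
\quad\textrm{for all real } a<b.
\end{equation}

Fix such a model. For a bounded interval $I$, let $u_I$ be the mean of $u$
on $I$, and let $n(I)$ be the number of discontinuities of $u$ in the
interior of $I$. Put
\begin{equation*}
S(I):=\begin{cases}\sin(\pi u_I/\theta) & \textrm{ if } 0<u_I<\theta,\\
0 & \textrm{ otherwise.}\end{cases}
\end{equation*}
This plays the part of the quantity $t(1-t)$ in \cite{San}. Since $u$
takes no value in $(0,\theta)$, we have
\begin{equation}\label{mixed}
S(I)>0 \Rightarrow n(I) \geq 1.
\end{equation}
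Finally, the oscillation of $u$ at scale $m>0$ is
\begin{equation*}
\omega(m):=\sup_{y \in \R}{|u_{[y,y+m]}-u_{[y+m,y+2m]}|}.
\end{equation*}

\begin{lemma}\label{itlem}
\emph{(Iteration lemma)} Suppose that $I$ is an interval of length $2m$
with $S(I)>0$. Then there is an interval $I' \subset I$ of length $m$ with
$S(I')>0$ and
\begin{equation*}
\frac{S(I')}{n(I')} \geq \frac{S(I)}{n(I)}.
\end{equation*}
If $\omega(m) \leq \theta/2$ then $I'$ can be chosen so that
\begin{equation}\label{gain}
\frac{S(I')}{n(I')} \geq \sqrt{2}\,\frac{S(I)}{n(I)}.
\end{equation}
\end{lemma}
\begin{proof}
Let $I^+$ and $I^-$ be the two halves of $I$, labelled so that their means
are $u_I+\eta$ and $u_I-\eta$ with $\eta \geq 0$. As an interval of length
$m$ slides from one half to the other, its mean varies continuously. So
some such interval $I'$ has $u_{I'}=u_I$. Since $n(I') \leq n(I)$, the
first claim follows.

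Now suppose that $\omega(m) \leq \theta/2$, so that $\eta \leq \theta/4$.
The means of $I^\pm$ lie in $[-\theta/4,5\theta/4]$, and
$\sin(\pi t/\theta) \leq 0$ for those $t$ in this range which are outside
$(0,\theta)$. Therefore
\begin{align*}
S(I^+)+S(I^-) & \geq
\sin\frac{\pi(u_I+\eta)}{\theta}+\sin\frac{\pi(u_I-\eta)}{\theta}\\
& = 2\cos(\pi\eta/\theta)S(I) \geq \sqrt{2}S(I).
\end{align*}
In particular $S$ is positive on at least one half. If (\ref{gain}) failed
for every half on which $S$ is positive, then summing over those halves
and using $n(I^+)+n(I^-) \leq n(I)$ would give
$S(I^+)+S(I^-)<\sqrt{2}S(I)$. This is a contradiction.
\end{proof}

Iterating, we find Fourier mass at almost every scale. Put
$\kappa(t):=\min\{t,t^{-1}\}$ for $t>0$, and $\kappa(0):=0$.
\begin{proposition}\label{mass}
Suppose that $w$ has a $(\theta,K,\Delta)$-model. Then for all but at most
$2\log_2K$ of the integers $j$ with
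\begin{equation}\label{range}
\frac{8\Delta}{\theta} \leq 2^j \leq \frac{N-\Delta}{2MK}
\end{equation}
we have
\begin{equation}\label{massbound}
\int_\T{|f(x)|\kappa(2^j|x|)dx} \geq \frac{\theta}{40}.
\end{equation}
\end{proposition}
\begin{proof}
We may assume that some $j$ satisfies (\ref{range}). Let $J$ be the
largest integer with $2^J \leq (N-\Delta)/(MK)$. Every $j$ in
(\ref{range}) then has $0 \leq j<J$.

By (\ref{disc}) we have $\int u \geq N-\Delta$. Also $u \leq M$, and
$\{u>0\}$ is a union of at most $K$ intervals. Hence $u \geq \theta$ on
some interval of length $2^J$. Sliding this interval out of the support of
$u$, we meet an interval $I_J$ of length $2^J$ and mean $\theta/2$. It has
$S(I_J)/n(I_J) \geq 1/K$.

Apply Lemma \ref{itlem} repeatedly to get
$I_J \supset I_{J-1} \supset \dots \supset I_0$, where $I_j$ has length
$2^j$. The ratio $S/n$ never decreases along this sequence, and it is
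multiplied by at least $\sqrt{2}$ at each $j$ with
$\omega(2^j) \leq \theta/2$. By (\ref{mixed}) it never exceeds $1$. There
are therefore at most $2\log_2K$ such $j$.

Let $j$ be any other integer satisfying (\ref{range}), and put $m:=2^j$.
Since $\omega(m)>\theta/2$, (\ref{disc}) gives an integer $k_0$ with
\begin{equation*}
\left|\sum_{i=0}^{m-1}{\big(w(k_0+i)-w(k_0+m+i)\big)}\right|
\geq \frac{m\theta}{2}-2\Delta \geq \frac{m\theta}{4}.
\end{equation*}
By Fourier inversion the left hand side is at most
\begin{equation*}
\int_\T{|f(x)|\,|1-e(mx)|\left|\sum_{i=0}^{m-1}{e(ix)}\right|dx}
=\int_\T{|f(x)|\frac{2\sin^2(\pi m x)}{|\sin \pi x|}dx}.
\end{equation*}
As $|\sin\pi x| \geq 2|x|$, the fraction here is at most
$\min\{\pi^2m^2|x|,|x|^{-1}\} \leq 10m\kappa(m|x|)$. This proves
(\ref{massbound}).
\end{proof}

\section{A model in physical space}\label{physical}

We now show that few sign changes force $w$ to have a model. It matters
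that $\theta$ is as large as a constant multiple of $1/d$. We can afford
to be far more generous with $K$ and $\Delta$.
\begin{proposition}\label{model}
Suppose that $d \leq \sqrt{\Lambda}$. Then $w$ has a
$(\theta,K,\Delta)$-model with
\begin{equation*}
\theta=\frac{1}{100d} \quad\textrm{and}\quad
K,\Delta \leq \exp(O(\Lambda^{9/10})).
\end{equation*}
\end{proposition}
The proof uses two lemmas. Write $L:=100d$. The first lemma shows that $w$
satisfies a short linear recurrence at all but a few places.
\begin{lemma}\label{filter}
Suppose that $d \leq \sqrt{\Lambda}$. Then there is a function
$r:\Z \rightarrow \Z$, supported on $\{0,\dots,L-1\}$ and not identically
zero, such that
\begin{equation*}
|\supp (r \ast w)| \leq \exp(O(\Lambda^{9/10})).
\end{equation*}
\end{lemma}
\begin{proof}
Put $H:=\lceil \Lambda^{1/10}\rceil$ and
$E:=\{x \in \T:\dist(x,Z) \geq \Lambda^{-4}\}$. By Lemma \ref{whitney},
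\begin{equation*}
\mu:=\int_E{|f|} \ll d\log\Lambda.
\end{equation*}
Choose $\rho:\{0,\dots,L-1\} \rightarrow \{-H,\dots,H\}$ uniformly at
random. Its values are independent and have mean zero, so
$\mathbb{E}|\wh{\rho}(x)|^2 \leq H^2L$ for every $x$. Hence
$\mathbb{E}\int_E{|f\wh{\rho}|} \leq H\sqrt{L}\mu$. By Markov's inequality
the number of $\rho$ with
\begin{equation}\label{flat}
\int_E{|f\wh{\rho}|} \leq 2H\sqrt{L}\mu
\end{equation}
is at least $\frac{1}{2}(2H+1)^L \geq H^L \geq \Lambda^{10d}$.

Every value of $\wh{\rho}$ has modulus at most $HL \leq \Lambda$, and the
disc of radius $\Lambda$ can be covered by at most $\Lambda^7$ squares of
side $\Lambda^{-2}$. Since $\Lambda^{7d}<\Lambda^{10d}$, there are distinct
$\rho$ and $\rho'$ satisfying (\ref{flat}) such that, for each $z \in Z$,
the numbers $\wh{\rho}(z)$ and $\wh{\rho'}(z)$ lie in a common square. Put
$r:=\rho-\rho'$.

We have $|\wh{r}| \leq 2\Lambda^{-2}$ on $Z$, and the derivative of
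$\wh{r}$ is bounded by $4\pi HL^2 \leq \Lambda^2$. Thus
$|\wh{r}| \leq 3\Lambda^{-2}$ outside $E$. Using (\ref{flat}) on $E$ and
Lemma \ref{whitney} outside it, we get
\begin{equation*}
\|\wh{r \ast w}\|_1 = \|f\wh{r}\|_1 \leq
4H\sqrt{L}\mu+3\Lambda^{-2}\|f\|_1
\ll \Lambda^{1/10}d^{3/2}\log\Lambda \ll \Lambda^{9/10}.
\end{equation*}
The function $r \ast w$ is integer-valued. It is not identically zero,
because $f$ and $\wh{r}$ are non-zero trigonometric polynomials. The
result now follows from Theorem \ref{mps}.
\end{proof}

The second lemma is where the non-negativity of $w$ gives the gap in the
values of the model. Put $Q:=(M+1)^L$.
\begin{lemma}\label{periodic}
Suppose that $r$ is supported on $\{0,\dots,L-1\}$ and $r(0) \neq 0$.
Suppose that $I$ is an interval of at least $LQ$ integers, possibly
infinite, on which $r \ast w$ vanishes. Then the restriction of $w$ to $I$
is periodic with some period $p \leq Q$, and its mean over a period is
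either $0$ or at least $1/L$.
\end{lemma}
\begin{proof}
Let $s<L$ be the largest element of $\supp r$. If $s=0$ then $w$ vanishes
on $I$, so assume that $s \geq 1$. For $k \in I$ we have
\begin{equation*}
r(0)w(k)+r(1)w(k-1)+\dots+r(s)w(k-s)=0.
\end{equation*}
Put $v_k:=(w(k-s),\dots,w(k-1))$. For $k \in I$, the number $w(k)$ is a
fixed linear function of $v_k$, and $v_{k+1}=Bv_k$ for a fixed linear map
$B$. This map is invertible because $r(s) \neq 0$.

There are at most $Q$ possibilities for $v_k$, so two of any $Q+1$
consecutive vectors coincide. Thus $B^pv_k=v_k$ for some $k \in I$ and
some $1 \leq p \leq Q$. All the vectors $v_k$ with $k \in I$ lie in one
orbit of the group generated by $B$, so the same identity holds for all of
them. Hence $w$ has period $p$ on $I$.

If $w$ vanishes at $L$ consecutive points of $I$, then some $v_k$ with
$k \in I$ is zero. In that case they all are, and $w$ vanishes on $I$.
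Otherwise every $L$ consecutive points of $I$ contribute at least $1$ to
the sum of $w$. The mean over $Lp$ consecutive points of $I$, which equals
the mean over a period, is then at least $1/L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
Take $r$ from Lemma \ref{filter}, and translate it so that the least
element of its support is $0$. Let $D:=\supp(r \ast w)$. The set
$\Z \setminus D$ consists of at most $|D|+1$ maximal intervals. Call one
of these \emph{long} if it has at least $LQ$ elements.

For each long interval $I$, define $u$ on $\bigcup_{k \in I}[k,k+1)$ to be
the mean of $w$ over a period in $I$. Put $u=0$ elsewhere. On the two
infinite intervals $w$ is periodic and finitely supported, so it vanishes.
Hence $u$ is a compactly supported step function with at most $K:=2|D|$
discontinuities. By Lemma \ref{periodic} its values lie in
$\{0\}\cup[1/L,M]$.

It remains to check (\ref{disc}). Replacing $a$ and $b$ by
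$\lceil a\rceil$ and $\lceil b\rceil$ leaves the sum unchanged and alters
the integral by at most $2M$. So it is enough to bound the sum of
$w(k)-u(k)$ over an interval of integers. Each point of $D$ contributes at
most $M$ in modulus, and each interval which is not long contributes at
most $MLQ$. In a long interval complete periods cancel, leaving at most
$MQ$. We may therefore take $\Delta \ll |D|LQ$. Since
$LQ \leq \exp(O(\sqrt{\Lambda}))$, the bound on $|D|$ completes the proof.
\end{proof}

\section{The result and its limitations}\label{result}

\begin{proof}[Proof of Theorem \ref{main}]
The polynomial $f$ has at least $d-1$ sign changes, so it suffices to show
that $d \gg \sqrt{\Lambda}$. We may assume that $d \leq \sqrt{\Lambda}$.
Take the model supplied by Proposition \ref{model}, which has
$\theta=1/(100d)$ and $K,\Delta \leq N^{o(1)}$.

There are at least $\Lambda/3$ integers $j$ with
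$N^{1/4} \leq 2^j \leq N^{1/2}$, and all of them satisfy (\ref{range}). We
discard two kinds.
\begin{enumerate}
\item Those for which (\ref{massbound}) fails. By Proposition \ref{mass}
there are $O(\Lambda^{9/10})$ of these.
\item Those for which $\Lambda^{-3} \leq 2^j|z| \leq \Lambda^3$ for some
$z \in Z$. There are $O(d\log\Lambda)$ of these.
\end{enumerate}
The set $\mathcal{J}$ of integers which remain has size at least
$\Lambda/4$.

Suppose that $j \in \mathcal{J}$ and $x \notin \mathcal{G}$. Then $x=0$,
or $|x| \geq 1/4$, or $|x|$ is within a factor of $2$ of $|z|$ for some
non-zero $z \in Z$. In each case $\kappa(2^j|x|) \leq 2\Lambda^{-3}$. By
Lemma \ref{whitney},
\begin{equation*}
\int_{\T \setminus \mathcal{G}}{|f(x)|\kappa(2^j|x|)dx} \ll
d\Lambda^{-2} \leq \Lambda^{-3/2}.
\end{equation*}
Since $\theta \geq \Lambda^{-1/2}/100$ and $N$ is large, the left hand
side is at most $\theta/80$. Subtracting from (\ref{massbound}) gives
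\begin{equation*}
\int_{\mathcal{G}}{|f(x)|\kappa(2^j|x|)dx} \geq \frac{\theta}{80}
\quad\textrm{for all } j \in \mathcal{J}.
\end{equation*}

Now $\sum_{j \in \Z}{\kappa(2^jt)} \leq 4$ for every $t>0$, so the
contributions of different scales add up. Summing over $\mathcal{J}$ and
applying Lemma \ref{good}, we obtain
\begin{equation*}
\frac{\Lambda}{4}\cdot\frac{\theta}{80} \leq 4\int_{\mathcal{G}}{|f|}
\leq 24Md.
\end{equation*}
As $\theta=1/(100d)$, this says that $\Lambda \ll d^2$.
\end{proof}

Theorem \ref{cosines} is far from a full answer to Question \ref{q}. The
bounds now stand at
\begin{equation*}
\sqrt{\log N} \ll \mathcal{Z}(N) \ll (N\log N)^{2/3},
\end{equation*}
and we have no reason to think that the lower one is sharp.

The two factors of $d$ in our final inequality have separate sources. One
is the gap $\theta$. Lemma \ref{periodic} cannot be improved by more than
a constant, since $\chi_{q\Z}$ satisfies a recurrence of order $q$ and has
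mean $1/q$. The other is Lemma \ref{good}, in which each sign change near
the origin allows a fresh bounded amount of mass. Even if one of these
factors were removed, our use of Theorem \ref{mps} would give no
information once $d$ exceeds $\log N$.

The work of Erd\'elyi, Sahasrabudhe and Bedert also treats coefficients of
both signs, and we do not improve on it in that generality. For such
coefficients a periodic pattern can have a non-zero mean much smaller than
$1/L$, so Lemma \ref{periodic} no longer supplies the gap.

\end{document}
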